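\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title{Hyperbolicity for the inviscid Burgers equation\\ with degenerate random forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the inviscid Burgers equation on a torus of any dimension, forced by Brownian or fractional Brownian motion, has a unique global minimiser, that this minimiser is hyperbolic, and that all solutions synchronise exponentially fast. The forcing only has to satisfy a condition of H\"ormander type, which holds generically for a single forced mode. The proof rests on a form of Norris' lemma that applies to anticipating curves.
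\end{abstract}

\tableofcontents

\section{Introduction}

In 2000, E, Khanin, Mazel and Sinai \cite{EKMS} described the stationary regime of the inviscid Burgers equation
\begin{equation}\label{e:burgers}
du+(u\cdot\nabla)u\,dt=\sum_{k=1}^m\nabla F_k(x)\,dB^k_t\;,\qquad u=b+\nabla\varphi\;,\qquad x\in\T^d=\R^d/\mathbb{Z}^d\;,
\end{equation}
in the case where $d=1$ and $B$ is a Brownian motion. The characteristics of this equation minimise a random action. They showed, for sufficiently rich forcing, that exactly one characteristic is never absorbed by a shock and extends to all times. This \emph{global minimiser} is a hyperbolic orbit, and its unstable manifold determines the structure of the stationary solution.

The extension of this picture to higher dimensions took two decades. Iturriaga and Khanin \cite{IK} constructed the stationary solution and proved uniqueness of the global minimiser. Khanin and Zhang \cite{KZ} proved hyperbolicity, and Iturriaga, Khanin and Zhang \cite{IKZ} deduced almost sure exponential convergence of solutions. The last two works treat independent kicks rather than white noise. For $d=1$, a simpler approach covering both kinds of forcing is due to Boritchev and Khanin \cite{BK}; see also \cite{Bor}.

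These results on uniqueness of the minimiser, hyperbolicity and exponential convergence are proved under a strong non-degeneracy assumption, typically that $F=(F_1,\dots,F_m)$ \emph{embeds} the torus into $\R^m$. This is the analogue of ellipticity, and it requires at least $d+1$ independent noises. Without it, the stationary solution is still unique and attracting \cite{IK,DS}, because the noise is occasionally small for a long time, but that mechanism gives neither hyperbolicity nor an exponential rate. A stationary solution for fractional noise in dimension one was constructed in \cite{SS}. For the two-dimensional Navier--Stokes equations, the step from elliptic to highly degenerate forcing was made by Hairer and Mattingly \cite{HM06}. As far as we know, the corresponding problem for the hyperbolic structure of \eqref{e:burgers} has remained open, even on the circle.

Here we replace the embedding assumption by a bracket condition. Under this condition we prove uniqueness and hyperbolicity of the global minimiser, and exponential convergence of all solutions (Theorem~\ref{theo:main}). The result holds in every dimension, for every mean velocity $b$, and for fractional Brownian motion with any Hurst parameter $H\in(0,1)$. It contains the white noise case with an embedding, for which we know of no earlier proof when $d\ge2$. More importantly, it shows that \emph{one} scalar noise acting through \emph{one} generic potential suffices, whatever the dimension.

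The obstacle to using brackets is that a minimiser depends on the whole future of the noise, so that It\^o calculus does not apply to it. We get around this with the idea by which Baudoin and Hairer \cite{BH} extended Norris' lemma \cite{Nor} to fractional Brownian motion. One freezes the integrand on a scale $\Delta$ and reads it off from the coarse-grained quadratic variation on a much finer scale $\delta$. The only probabilistic input concerns the noise itself, so the integrand may depend on the noise in any way. Related non-adapted statements appear in \cite{MP,HM11,HP}.

Section~\ref{sec:var} sets up the variational description of \eqref{e:burgers}, and Section~\ref{sec:norris} proves the form of Norris' lemma that we need. The main theorem is stated and proved in Section~\ref{sec:main}. In Section~\ref{sec:single} we apply it to a single forced mode, and obtain a necessary and sufficient condition for analytic potentials on the circle.

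\section{The variational description of the solutions}\label{sec:var}

Throughout, $F\colon\T^d\to\R^m$ is smooth, $b\in\R^d$ is fixed, and $(B_t)_{t\in\R}$ is an $m$-dimensional fractional Brownian motion with Hurst parameter $H\in(0,1)$. Repeated indices $k$ are summed from $1$ to $m$. We use the following standard facts.
\begin{enumerate}
\item The paths of $B$ are locally H\"older continuous of every order below $H$. Their oscillation $\omega_I$ over a compact interval $I$ has moments of all orders.
\item The shifts $\vartheta_tB=B_{t+\cdot}-B_t$ preserve the law of $B$ and are mixing.
\item If $h\in C_c^\infty(\R;\R^m)$, then the laws of $B$ and $B+\int_0^\cdot h$ are equivalent. Indeed, the squared Cameron--Martin norm of the shift is a multiple of $\int|\hat h(\xi)|^2|\xi|^{2H-1}d\xi<\infty$. In particular, $B$ has full support on compact intervals.
\end{enumerate}

For absolutely continuous $f$ we set $\int_s^tf\,dB=f_tB_t-f_sB_s-\int_s^t\dot f_rB_r\,dr$, which depends only on the increments of $B$ in $[s,t]$. The action of a curve $\gamma\in W^{1,2}(I;\T^d)$ on $I=[s,t]$ is
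\[
A_I(\gamma)=\frac12\int_s^t|\dot\gamma_r-b|^2\,dr+\int_s^tF_k(\gamma_r)\,dB^k_r\;.
\]
This is a smooth functional on $W^{1,2}$. Let $A_I(x,y)$ be its infimum over curves from $x$ to $y$; we also write $A_{s,t}$ for $A_I$. A curve realising this infimum is a \emph{minimiser} on $I$. A \emph{global minimiser} is a curve defined on $\R$ which is a minimiser on every compact interval. As usual, the solution of \eqref{e:burgers} starting from $b+\nabla\varphi$ at time $s$ is defined as $b+\nabla S_{s,t}\varphi$, where
\[
S_{s,t}\varphi(y)=\min_x\bigl(\varphi(x)+A_{s,t}(x,y)\bigr)\;.
\]

The Euler--Lagrange equation of the action is
\begin{equation}\label{e:EL}
\dot x=v\;,\qquad dv=\nabla F_k(x)\,dB^k\;.
\end{equation}
It means that $w=v-\nabla F_k(x)B^k$ satisfies $\dot w=-D^2F_k(x)v\,B^k$. In the variables $(x,w)$ this is an ordinary differential equation, so its solutions are unique and depend smoothly on their initial data. A \emph{Jacobi field} along a solution is a curve $J$ such that $(J,\dot J)$ solves the linearisation of \eqref{e:EL}.

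\begin{lemma}\label{lem:apriori}
For every compact interval $I$, minimisers exist between any two points, they solve \eqref{e:EL}, and they form a compact subset of $C^1(I)$. The quantity $A_I(x,y)$ is continuous in $(x,y,B)$. If $|I|=1$, then every minimiser satisfies $|\dot\gamma|\le C(1+\omega_I)^2$, and $S_I\varphi$ is semiconcave with constant $C(1+\omega_I)^2$ for every continuous $\varphi$.
\end{lemma}

\begin{proof}
Let $I=[0,1]$; for other lengths only the constants change. The noise term of the action is continuous along weakly convergent sequences in $W^{1,2}$, is linear in $B$, and is bounded by $C\omega_I(1+\|\dot\gamma\|_{L^2})$. Minimisers therefore exist, and comparison with a straight line gives $\|\dot\gamma\|_{L^2}\le C(1+\omega_I)$. The continuity of $A_I(x,y)$ follows.

The first variation gives \eqref{e:EL}, which shows that the oscillation of $\dot\gamma$ is at most $C\omega_I(1+\|\dot\gamma\|_{L^1})$. This proves the bound on $\dot\gamma$, and compactness follows from continuous dependence on the initial data. Semiconcavity is obtained by using the competitors $\gamma_r\pm r\eta$ with $|\eta|\le1$: the second derivative of their action in $\eta$ is at most $C(1+\omega_I)^2$.
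\end{proof}

We next recall the construction of the stationary solution, following \cite{IK,DS}. Call an interval $I$ \emph{$\eps$-quiet} if $\osc_{x,y}A_I(x,y)\le\eps$. If $B$ is constant on $I$, then $0\le A_I(x,y)\le d/(8|I|)$. By continuity and full support, $[0,T]$ is thus $\eps$-quiet with positive probability once $T$ is large. Let $\Omega_0$ be the set of paths which have, for every $\eps$, $\eps$-quiet intervals arbitrarily far in the past and in the future. It has probability one. It is invariant under time shifts and under changes of the increments in a bounded interval.

Fix $B\in\Omega_0$. The maps $S_{s,t}$ do not increase the oscillation of the difference of two functions, and $\osc S_I\varphi\le\eps$ if $I$ is $\eps$-quiet. Hence, as $s\to-\infty$, the functions $S_{s,t}\varphi$ converge uniformly modulo constants to a limit $\psi_t^-$ which does not depend on $\varphi$. Modulo constants, $\psi_t^-$ depends only on the increments of $B$ before $t$. Reversing time, we obtain $\psi_t^+$, which depends only on the increments after $t$. We choose the constants so that, for $s<t$,
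\[
\psi^-_t=S_{s,t}\psi^-_s\;,\qquad \psi_s^+(x)=\min_y\bigl(A_{s,t}(x,y)+\psi^+_t(y)\bigr)\;.
\]
Then the minimum of $Q_t=\psi^-_t+\psi^+_t$ does not depend on $t$, and we normalise it to be $0$. With this choice $Q_t(B)=Q_0(\vartheta_tB)$.

The \emph{excess} of a curve $\gamma$ on $I=[s,t]$ is
\[
\CE_I(\gamma)=\psi^-_s(\gamma_s)+A_I(\gamma)+\psi^+_t(\gamma_t)\;.
\]
It follows from the definitions that $\min\CE_I=0$ and that
\begin{equation}\label{e:mono}
0\le Q_r(\gamma_r)\le\CE_{I'}(\gamma)\le\CE_I(\gamma)\;,\qquad r\in I'\subset I\;.
\end{equation}
A curve with zero excess on $I$ can be continued, one unit of time after another, by curves realising the minima that define $\psi^\pm$. The result has zero excess on every interval, and is therefore a global minimiser.

Let $\sigma$ be such a curve. For a minimiser $\gamma$ on $I=[s,t]$, the cost of exchanging $\gamma$ and $\sigma$ across $I$ is
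\[
c_I(\gamma)=A_I(\sigma_s,\gamma_t)+A_I(\gamma_s,\sigma_t)-A_I(\gamma)-A_I(\sigma)\;.
\]
Note that $c_I(\gamma)\le2\eps$ if $I$ is $\eps$-quiet.

\begin{lemma}\label{lem:swap}
Let $s<s'\le t'<t$, let $\gamma$ be a minimiser on $[s,t]$, and set $c=c_{[s,s']}(\gamma)+c_{[t',t]}(\gamma)$. Then $\CE_{[s',t']}(\gamma)\le c$. Furthermore, there is a curve $\tilde\gamma$ with the same endpoints as $\gamma$, equal to $\sigma$ on $[s',t']$, such that $A_{s,t}(\tilde\gamma)\le A_{s,t}(\gamma)+c$.
\end{lemma}

\begin{proof}
Let $\tilde\gamma$ go optimally from $\gamma_s$ to $\sigma_{s'}$, follow $\sigma$ until $t'$, and go optimally to $\gamma_t$. Define $\hat\gamma$ in the same way with the roles of $\gamma$ and $\sigma$ exchanged. Then
\[
c=\bigl(A_{s,t}(\tilde\gamma)-A_{s,t}(\gamma)\bigr)+\bigl(A_{s,t}(\hat\gamma)-A_{s,t}(\sigma)\bigr)\;.
\]
The first term is non-negative because $\gamma$ is a minimiser. The second equals $\CE_{[s,t]}(\hat\gamma)$, which is at least $\CE_{[s',t']}(\gamma)\ge0$ by \eqref{e:mono}.
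\end{proof}

Taking the two outer intervals to be quiet, we see that \emph{every} global minimiser has zero excess on every interval. We shall also need to know that global minimisers move around.

\begin{lemma}\label{lem:cross}
Let $e\in\R^m$ and $f=e\cdot F$, and let $\min f<\ell<\max f$. Almost surely, every global minimiser meets the level set $\{f=\ell\}$ at arbitrarily large times.
\end{lemma}

\begin{proof}
Suppose first that $B_r=Ler$ on $[0,1]$, with $L>0$. A curve which stays in $\{f\ge\ell\}$ has action at least $L\ell$. On the other hand, any two points are joined by a curve which rests at a minimum of $f$ during $[\eps,1-\eps]$ and has action at most $C/\eps+L(\min f+2\eps\osc f)$. If we take $\eps$ small and then $L$ large, every minimiser on $[0,1]$ must enter $\{f<\ell\}$.

The same holds for all $B$ in a uniform neighbourhood of this path, since minimisers for a convergent sequence of paths accumulate uniformly on minimisers for the limit. By full support and ergodicity, such unit intervals occur at arbitrarily large times. Replacing $e$ by $-e$, we also get visits to $\{f>\ell\}$, and the claim follows by continuity.
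\end{proof}

\section{Norris' lemma along anticipating solutions}\label{sec:norris}

The aim of this section is Corollary~\ref{cor:brackets}. It says that a function which vanishes along a solution of a system like \eqref{e:EL} has all its derivatives along the driving vector fields vanishing as well. We begin with the behaviour of the coarse-grained quadratic variation. For a dyadic interval $I$ and a dyadic $\delta\le|I|$, define the $m\times m$ matrix
\[
M_{I,\delta}=\delta^{1-2H}\sum_{j:\,[j\delta,(j+1)\delta]\subset I}(B_{(j+1)\delta}-B_{j\delta})\otimes(B_{(j+1)\delta}-B_{j\delta})\;.
\]

\begin{lemma}\label{lem:QV}
Almost surely, $M_{I,\delta}\to|I|\,\mathrm{Id}$ as $\delta=2^{-n}\to0$, for every dyadic interval $I$.
\end{lemma}

\begin{proof}
The mean of $M_{I,\delta}$ is $|I|\,\mathrm{Id}$. The correlation $\rho(j)$ of two increments at lag $j$ satisfies $|\rho(j)|\le C(1+|j|)^{2H-2}$. By Wick's formula, each entry of $M_{I,\delta}$ has variance at most
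\[
2|I|\,\delta\sum_{|j|\le|I|/\delta}\rho(j)^2\le C_I\,\delta^\kappa\;,
\]
for any $0<\kappa<\min(1,4-4H)$. This is summable over dyadic $\delta$.
\end{proof}

From now on we fix a path $B$ with this property and with the H\"older regularity recalled above. The rest of the section is deterministic. The next statement is a qualitative form, valid for all $H$, of the version of Norris' lemma in \cite{BH}, and we use the two-scale argument of that article.

\begin{proposition}\label{prop:norris}
Let $y$ and $\beta$ be continuous on a compact interval, with values in $\R$ and $\R^m$, and assume that, uniformly as $t-s\downarrow0$,
\[
y_t-y_s=\langle\beta_s,B_t-B_s\rangle+o\bigl((t-s)^H\bigr)\;.
\]
If $y$ vanishes identically, then so does $\beta$.
\end{proposition}

\begin{proof}
Let $I=[s,s+\Delta]$ be a dyadic subinterval, and set $\theta=\sup_{r\in I}|\beta_r-\beta_s|$. For each interval $[j\delta,(j+1)\delta]\subset I$ we have
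\[
|\langle\beta_s,B_{(j+1)\delta}-B_{j\delta}\rangle|\le\theta\,|B_{(j+1)\delta}-B_{j\delta}|+o(\delta^H)\;.
\]
Taking the $\ell^2$ norm over $j$ and multiplying by $\delta^{1/2-H}$ gives
\[
\langle\beta_s,M_{I,\delta}\beta_s\rangle^{1/2}\le\theta\,(\operatorname{tr}M_{I,\delta})^{1/2}+o(1)\;.
\]
As $\delta\to0$, this becomes $|\beta_s|\le\sqrt m\,\theta$. Letting $\Delta\to0$, we find that $\beta$ vanishes at the interior dyadic points, and hence everywhere.
\end{proof}

\begin{remark}
The exceptional set of paths is that of Lemma~\ref{lem:QV}. It does not depend on $y$ or $\beta$, so we are free to choose these after looking at all of $B$.
\end{remark}

\begin{corollary}\label{cor:brackets}
Let $G_1,\dots,G_m\colon\R^n\to\R^n$ be smooth, and let $z=(x,v)$ solve $\dot x=v$, $dv=G_k(x)\,dB^k$ on an interval $I$ of positive length. Set $Y_0=v\cdot\partial_x$ and $Y_k=G_k(x)\cdot\partial_v$. If a smooth function $g$ satisfies $g(z_t)=0$ for all $t\in I$, then so does $Y_{i_1}\cdots Y_{i_p}g$, for all $i_1,\dots,i_p\in\{0,\dots,m\}$.
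\end{corollary}

\begin{proof}
By induction it suffices to treat $p=1$, and we may take $I$ compact. Write $\delta B=B_t-B_s$. The definition of the integral gives
\[
v_t-v_s=G_k(x_s)\,\delta B^k+\int_s^tDG_k(x_r)v_r\,(B^k_t-B^k_r)\,dr=G_k(x_s)\,\delta B^k+o(t-s)\;.
\]
Also $x_t-x_s=(t-s)v_s+o(t-s)$. The fields $Y_1,\dots,Y_m$ commute, so Taylor's formula yields, for $L$ with $(L+1)H>1$,
\begin{equation}\label{e:taylor}
g(z_t)-g(z_s)=(t-s)Y_0g(z_s)+\sum_{1\le|\alpha|\le L}\frac{(\delta B)^\alpha}{\alpha!}\,Y^\alpha g(z_s)+o(t-s)\;,
\end{equation}
uniformly on $I$. Here $Y^\alpha=Y_1^{\alpha_1}\cdots Y_m^{\alpha_m}$.

Apart from the terms with $|\alpha|=1$, the right hand side is $o((t-s)^H)$. Proposition~\ref{prop:norris} therefore shows that $Y_kg$ vanishes along $z$ for $k\ge1$. Repeating the argument, we find that all the $Y^\alpha g$ vanish along $z$. Then \eqref{e:taylor} reduces to $(t-s)Y_0g(z_s)=o(t-s)$, so that $Y_0g$ vanishes along $z$ too.
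\end{proof}

\section{Uniqueness and hyperbolicity under H\"ormander's condition}\label{sec:main}

On the phase space $\T^d\times\R^d$, consider the vector fields $X_0=v\cdot\partial_x$ and $X_k=\nabla F_k\cdot\partial_v$ which drive \eqref{e:EL}. Define the family of functions
\[
\CO=\bigl\{X_{i_1}\cdots X_{i_p}F_k\;:\;p\ge0,\ 0\le i_1,\dots,i_p\le m,\ 1\le k\le m\bigr\}\;.
\]
We call a point $z$ of the phase space \emph{regular} if
\begin{itemize}
\item[(a)] the differentials $dg(z)$, $g\in\CO$, span the cotangent space at $z$;
\item[(b)] for every $z'\ne z$ there is $g\in\CO$ with $g(z)\ne g(z')$.
\end{itemize}
Up to sign, the Hamiltonian vector fields of the elements of $\CO$ are the brackets $[X_{i_1},[\dots,[X_{i_p},X_k]\dots]]$. Thus (a) is exactly the parabolic H\"ormander condition for \eqref{e:EL} at $z$. Condition (b) excludes symmetries. We need these properties above a single level set only.

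\begin{assumption}\label{ass:H}
There are $e\in\R^m$ and a number $\ell$ strictly between the minimum and the maximum of $e\cdot F$ such that every point $(x,v)$ with $e\cdot F(x)=\ell$ is regular.
\end{assumption}

If $F$ is an embedding, then the functions $F_k$ and $X_0F_k$ already make every point regular. Our main result reads as follows.

\begin{theorem}\label{theo:main}
Let $d,m\ge1$, $H\in(0,1)$ and $b\in\R^d$, and let $F$ satisfy Assumption~\ref{ass:H}. There is a deterministic $\lambda>0$ such that, almost surely, the following holds.
\begin{enumerate}
\item There is exactly one global minimiser $\sigma$.
\item The linearisation of \eqref{e:EL} along $\sigma$ has $d$ Lyapunov exponents at most $-\lambda$ and $d$ Lyapunov exponents at least $\lambda$.
\item There is a finite random constant $C$ such that, for all $\tau\ge1$ and all $\varphi\in C(\T^d)$,
\[
\osc\bigl(S_{s,t}\varphi-\psi^-_t\bigr)+\bigl\|\nabla S_{s,t}\varphi-\nabla\psi^-_t\bigr\|_{L^2}\le Ce^{-\lambda\tau}\;,
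\]
both for $[s,t]=[0,\tau]$ and for $[s,t]=[-\tau,0]$.
\end{enumerate}
\end{theorem}

The proof has three stages. Concavity of the minimal action as a function of the noise shows that a curve with small excess sees nearly the same values of $F$ as $\sigma$. Norris' lemma upgrades this to control of the curve itself. Finally, exchanging two nearby minimisers slowly is cheap, which makes the excess contract.

The first stage is a continuous time version of the convexity arguments in \cite{IK,KZ}. Fix a countable family $\mathcal D\subset C_c^\infty(\R;\R^m)$ with the following property: a continuous function on an open interval vanishes as soon as it is orthogonal to all elements of $\mathcal D$ supported there. Write $L_h(\gamma)=\int h_r\cdot F(\gamma_r)\,dr$.

\begin{lemma}\label{lem:concave}
Almost surely, for each $h\in\mathcal D$ there is $C_h<\infty$ such that
\begin{equation}\label{e:concave}
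|L_h(\gamma)-L_h(\sigma)|^2\le4C_h\,\CE_I(\gamma)
\end{equation}
for every global minimiser $\sigma$, every interval $I$ containing the support of $h$, and every curve $\gamma$ on $I$.
\end{lemma}

\begin{proof}
By \eqref{e:mono} we may fix $I=[s,t]$ to be the convex hull of the support of $h$. For $B\in\Omega_0$, the function
\[
g_B(c)=\min_\gamma\bigl(\CE_I(\gamma)+cL_h(\gamma)\bigr)\;,\qquad c\in\R\;,
\]
is concave and Lipschitz, and $g_B(0)=0$. Put $B^c=B+c\int_0^\cdot h$. Replacing $B$ by $B^c$ adds $cL_h$ to $A_I$, and changes $\psi_s^-$ and $\psi_t^+$ only by constants. Hence $g_{B^c}(c')=g_B(c+c')-g_B(c)$.

Let $N$ be the set of $B\in\Omega_0$ for which there is no $C$ such that
\[
g_B(c)+g_B(-c)\ge-Cc^2\qquad\text{for all }c\in\R\;.
\]
A concave function has a second order expansion at almost every point. So, for every $B\in\Omega_0$, we have $B^c\notin N$ for almost every $c$. By Fubini's theorem there is $c$ with $\P(B^c\in N)=0$. Since the laws of $B^c$ and $B$ are equivalent, $\P(N)=0$.

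For $B\notin N$, use $\gamma$ as a competitor in $g_B(c)$ and $\sigma$ in $g_B(-c)$. This gives
\[
-C_hc^2\le\CE_I(\gamma)+c\bigl(L_h(\gamma)-L_h(\sigma)\bigr)
\]
for all $c$, which is \eqref{e:concave}.
\end{proof}

\begin{proposition}\label{prop:nondeg}
Under Assumption~\ref{ass:H}, almost surely, the global minimiser $\sigma$ is unique and, for every $r\in\R$,
\[
a_r:=1\wedge\inf_{x\ne\sigma_r}\frac{Q_r(x)}{\dist(x,\sigma_r)^2}>0\;.
\]
\end{proposition}

\begin{proof}
Let $\sigma$ be a global minimiser and write $z=(\sigma,\dot\sigma)$. By Lemma~\ref{lem:cross}, $z_t$ is regular for arbitrarily large $t$.

Let $\sigma'$ be another global minimiser, and write $z'=(\sigma',\dot\sigma')$. Its excess vanishes, so \eqref{e:concave} shows that $F(\sigma_t)=F(\sigma'_t)$ for all $t$. After lifting to $\R^{2d}$, the pair $(\sigma,\sigma')$ solves a system of the form considered in Corollary~\ref{cor:brackets}. Applying the corollary to the functions $F_k(x)-F_k(x')$, we get $g(z_t)=g(z'_t)$ for all $g\in\CO$ and all $t$. By (b), $z_t=z'_t$ at a regular time. Hence $\sigma=\sigma'$, by uniqueness for \eqref{e:EL}.

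We record a consequence of uniqueness. Let $\gamma^j\ne\sigma$ be minimisers on a compact interval $I=[r,T]$ with $\CE_I(\gamma^j)\to0$. They form a relatively compact set in $C^1$. Every limit point has zero excess, so it extends to a global minimiser and equals $\sigma$. Hence the distance $\eps_j>0$ between $(\gamma^j_r,\dot\gamma^j_r)$ and $z_r$ tends to $0$. By smooth dependence on the initial data, along a subsequence,
\begin{equation}\label{e:blowup}
\eps_j^{-1}(\gamma^j-\sigma)\to J\quad\text{in }C^1(I)\;,
\end{equation}
where $J$ is a non-zero Jacobi field along $\sigma$.

Suppose now that $a_r=0$, so that there are $x_j\ne\sigma_r$ with $Q_r(x_j)=o(\dist(x_j,\sigma_r)^2)$. Choose $T$ such that $z_{t_0}$ is regular for some $t_0\in(r,T)$. Let $\gamma^j$ start from $x_j$ and realise the minimum which expresses $\psi_r^+(x_j)$ in terms of $\psi_T^+$. Then
\[
\CE_{[r,T]}(\gamma^j)=Q_r(x_j)=o(\eps_j^2)\;.
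\]
Divide \eqref{e:concave} by $\eps_j^2$ and use \eqref{e:blowup}. We obtain $\int h\cdot DF(\sigma)J=0$ for all $h\in\mathcal D$ supported in $(r,T)$. Thus $DF(\sigma_t)J_t=0$ on $[r,T]$.

The pair $(\sigma,J)$ also solves a system of the form considered in Corollary~\ref{cor:brackets}, with $G_k(x,J)=(\nabla F_k(x),D^2F_k(x)J)$. The corresponding fields $Y_i$ are the tangent lifts of the $X_i$. Writing $\zeta=(J,\dot J)$, we therefore have
\[
Y_i\bigl(dg(z)\zeta\bigr)=d(X_ig)(z)\zeta\;.
\]
The corollary now gives $dg(z_t)\zeta_t=0$ for all $g\in\CO$ and $t\in[r,T]$. By (a), $\zeta_{t_0}=0$. This contradicts $J\ne0$.
\end{proof}

By uniqueness, $\sigma_r(B)=\sigma_0(\vartheta_rB)$ and $a_r(B)=a_0(\vartheta_rB)$. The ergodic theorem then yields
\begin{equation}\label{e:erg}
\frac1t\int_0^ta_r\,dr\to\bar a:=\E a_0>0\qquad\text{almost surely}\;.
\end{equation}
This is all that we need to know about the size of $a_r$.

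That a non-degenerate minimum of $Q$ should force hyperbolicity is the guiding principle of \cite{KZ,IKZ}, where it is implemented with Green bundles (see also \cite{Arn}) and Pesin theory. We use instead the classical localisation identity for the second variation of the action along $\sigma$,
\[
\CI(\eta,\eta')=\int\dot\eta\cdot\dot\eta'\,dr+\int D^2F_k(\sigma)[\eta,\eta']\,dB^k\;.
\]
The second term depends only on $\eta\otimes\eta'$. Expanding the first, we get, for scalar Lipschitz functions $\chi_1$ and $\chi_2$,
\begin{equation}\label{e:IMS}
\CI(\chi_1y,\chi_2y)=\CI(y,\chi_1\chi_2y)+\int\dot\chi_1\dot\chi_2\,|y|^2\,dr\;.
\end{equation}

\begin{lemma}\label{lem:cheap}
Almost surely, for every compact interval $I$ with $\int_Ia_r\,dr>4$, there is $q>0$ such that
\[
c_I(\gamma)\le\tfrac14\,\CE_I(\gamma)
\]
for every minimiser $\gamma$ on $I$ with $\CE_I(\gamma)\le q$.
\end{lemma}

\begin{proof}
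Otherwise there are minimisers $\gamma^j\ne\sigma$ with $\CE_j:=\CE_I(\gamma^j)\to0$ and $c_I(\gamma^j)>\CE_j/4$. Pass to a subsequence satisfying \eqref{e:blowup}, and write $y=\gamma^j-\sigma$, so that $\|y\|_{C^1}=O(\eps_j)$. By \eqref{e:mono},
\begin{equation}\label{e:ay}
a_r|y_r|^2\le\CE_j\qquad\text{for all }r\in I\;.
\end{equation}
Applying this at a time where $J_r\ne0$ shows that $\eps_j^2=O(\CE_j)$.

Let $\chi$ increase from $0$ to $1$ across $I$, with $\dot\chi=a/\int_Ia$, and set $\bar\chi=1-\chi$. We use $\sigma+\chi y$ and $\sigma+\bar\chi y$ as competitors and expand the action around $\sigma$. The terms of order zero and one cancel, so that
\begin{align*}
c_I(\gamma^j)&\le A_I(\sigma+\chi y)+A_I(\sigma+\bar\chi y)-A_I(\sigma+y)-A_I(\sigma)\\
&=-\CI(\chi y,\bar\chi y)+O(\eps_j^3)\;.
\end{align*}
The variation $\chi\bar\chi y$ vanishes at both ends of $I$. The first derivative of $A_I$ in this direction is therefore zero both at $\sigma$ and at $\sigma+y$. Subtracting these two identities gives $\CI(y,\chi\bar\chi y)=O(\eps_j^3)$. By \eqref{e:IMS} and \eqref{e:ay},
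\[
c_I(\gamma^j)\le\int_I\dot\chi^2|y|^2\,dr+O(\eps_j^3)\le\frac{\CE_j}{\int_Ia}+O(\CE_j^{3/2})\;.
\]
For large $j$ this is less than $\CE_j/4$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
The first statement is contained in Proposition~\ref{prop:nondeg}. We prove the third statement and then the second, and take the smaller of the two rates.

\medskip\noindent\emph{Exponential convergence.}
By \eqref{e:erg} and Lemma~\ref{lem:cheap}, there are deterministic $n$ and $q>0$ such that the conclusion of that lemma holds for $I=[0,n]$, with this $q$, with probability $p>0$. Call the block $[jn,(j+1)n]$ \emph{good} if the same conclusion holds for it.

Let $[s,t]$ be $[0,\tau]$ or $[-\tau,0]$, and divide it into four equal parts. By the ergodic theorem, almost surely, the following holds for all large $\tau$. The first and the last part each contain a $(q/4)$-quiet interval. The two middle parts each contain at least $K=\lfloor p\tau/(5n)\rfloor$ good blocks. Denoting the midpoint of $[s,t]$ by $r$, we label these blocks so that
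\[
I_1<\dots<I_K\le r\le I'_K<\dots<I'_1\;.
\]

Let $\gamma$ be any minimiser on $[s,t]$, and let $e_j$ be its excess on the convex hull of $I_j\cup I_j'$. Lemma~\ref{lem:swap}, applied with the two quiet intervals, gives $e_1\le q$. If $e_j\le q$, then by \eqref{e:mono} and the definition of a good block,
\[
c_{I_j}(\gamma)+c_{I'_j}(\gamma)\le e_j/2\;.
\]
Lemma~\ref{lem:swap} then gives $e_{j+1}\le e_j/2$. For $j=K$, the second part of that lemma shows that $\gamma$ can be made to pass through $\sigma_r$ at an extra cost of at most $q2^{-K}$. Therefore, for all $x,y\in\T^d$,
\[
0\le A_{s,r}(x,\sigma_r)+A_{r,t}(\sigma_r,y)-A_{s,t}(x,y)\le q2^{-K}\;.
\]
It follows that $\osc\bigl(S_{s,t}\varphi-A_{r,t}(\sigma_r,\cdot)\bigr)\le q2^{-K}$ for every $\varphi$. Since $\psi_t^-=S_{s,t}\psi_s^-$, we conclude that
\[
\osc\bigl(S_{s,t}\varphi-\psi^-_t\bigr)\le2q\,2^{-K}\;.
\]
Bounded values of $\tau\ge1$ are absorbed in the constant $C$.

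To pass to gradients, let $f_1$ and $f_2$ be functions on $\T^d$ with $D^2f_i\le\Lambda$. The measure $\Delta f_i$ has total mass zero, and so has total variation at most $2d\Lambda$. Mollifying and integrating by parts, we get
\[
\|\nabla(f_1-f_2)\|_{L^2}^2\le4d\Lambda\,\osc(f_1-f_2)\;.
\]
By Lemma~\ref{lem:apriori} we can take $\Lambda=C(1+\omega_{[t-1,t]})^2$, which almost surely grows at most polynomially in $t$. This proves the third statement.

\medskip\noindent\emph{Hyperbolicity.}
The linearisation along $\sigma$ is a symplectic cocycle over $\vartheta_1$. By Lemma~\ref{lem:apriori} and Gronwall's inequality, the logarithms of the norms of its time-one map and of the inverse map are at most $C(1+\omega_{[0,1]})^3$. Oseledets' theorem thus applies, and the exponents are deterministic and come in opposite pairs. It suffices to find $d$ of them which are negative.

For compactly supported $\eta\in W^{1,2}$, the increase of action from $\sigma$ to $\sigma+\eps\eta$ is the excess of the latter curve. By \eqref{e:mono} it is at least $a_r\eps^2|\eta_r|^2$ for small $\eps$. Hence
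\begin{equation}\label{e:index}
a_r|\eta_r|^2\le\tfrac12\,\CI(\eta,\eta)\qquad\text{for all }r\;.
\end{equation}
In particular, there are no conjugate points along $\sigma$. Given $\xi\in\R^d$ and $T\ge1$, there is thus a unique Jacobi field $J^T$ on $[0,T]$ with $J^T_0=\xi$ and $J^T_T=0$, and it minimises $\CI$ among fields with these boundary values. Extend it by $0$ after $T$, and set
\[
R(r)=\sup_{\rho\ge r}a_\rho|J^T_\rho|^2\;.
\]
Extend $J^T$ to negative times by $(1+r)_+\xi$, and compare it with the field $(1-|r|)_+\xi$. Then \eqref{e:index} gives $R(0)\le C|\xi|^2$, with $C$ independent of $T$.

Let $0\le r<r'\le T$ be such that $\int_r^{r'}a=1$. Let $\chi$ vanish before $r$, equal $1$ after $r'$, and satisfy $\dot\chi=a$ in between. Since $J^T$ is a Jacobi field and $\chi^2J^T$ vanishes at $0$ and $T$, we have $\CI(J^T,\chi^2J^T)=0$. By \eqref{e:index} and \eqref{e:IMS},
\[
R(r')\le\tfrac12\,\CI(\chi J^T,\chi J^T)=\tfrac12\int_r^{r'}a_\rho^2\,|J^T_\rho|^2\,d\rho\le\tfrac12R(r)\;.
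\]
Iterating, we obtain
\begin{equation}\label{e:decay}
a_r|J^T_r|^2\le2C|\xi|^2\,2^{-\int_0^ra}\;,\qquad r\ge0\;.
\end{equation}

Since $a_r>0$ for all $r$, there is a random variable $\kappa(B)>0$ such that every Jacobi field satisfies
\[
\int_0^1a_r|J_r|^2\,dr\ge\kappa(B)\bigl(|J_0|^2+|\dot J_0|^2\bigr)\;.
\]
The initial data of the $J^T$ are therefore bounded. Along a sequence $T\to\infty$, we obtain a Jacobi field $J$ with $J_0=\xi$ which satisfies \eqref{e:decay}. Choose $\kappa_0>0$ with $\P(\kappa\ge\kappa_0)>0$. Almost surely, there are infinitely many integers $j>0$ with $\kappa(\vartheta_jB)\ge\kappa_0$. At these times
\[
|J_j|^2+|\dot J_j|^2\le C'\,2^{-\int_0^ja}\;.
\]
By \eqref{e:erg}, the Lyapunov exponent of $(J_0,\dot J_0)$ is at most $-\frac12\bar a\log2$. As $\xi$ is arbitrary, the vectors with this property form a space of dimension at least $d$. This completes the proof.
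\end{proof}

\section{Forcing by a single mode}\label{sec:single}

We now take $m=1$, so that $F$ is a scalar function. It is then never an embedding. Moreover, H\"ormander's condition fails at the points $(x,0)$ with $\nabla F(x)=0$, which are fixed by \eqref{e:EL}. Assumption~\ref{ass:H} avoids these points. By Sard's theorem, it holds as soon as $F$ is not constant and
\begin{equation}\label{e:suff}
\text{every point $(x,v)$ with $\nabla F(x)\ne0$ is regular.}
\end{equation}
We check this using the following functions of $x$ alone, which belong to $\CO$:
\[
f_0=F\;,\qquad f_{n+1}=X_1X_0f_n=\nabla F\cdot\nabla f_n\;.
\]
The first argument is a dimension count, as in Takens' embedding theorem \cite{Tak}. By the degree of a trigonometric polynomial we mean the largest $\ell^1$ norm of its frequencies.

\begin{proposition}\label{prop:generic}
Let $F^0\in C^\infty(\T^d)$, and let $\mathcal P$ be the space of real trigonometric polynomials of degree at most $3d+5$. For Lebesgue almost every $P\in\mathcal P$, the potential $F=F^0+P$ satisfies Assumption~\ref{ass:H}. The conclusions of Theorem~\ref{theo:main} then hold for all $H$ and $b$.
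\end{proposition}

\begin{proof}
Set $N=2d+2$. For $x\ne y$, the space $\mathcal P$ contains elements with any prescribed $(N+1)$-jet at $x$ and vanishing $N$-jet at $y$. Indeed, as functions of $\xi\in\T^d$, take the products of
\[
\Bigl(\sum_{i=1}^d\bigl(1-\cos2\pi(\xi_i-y_i)\bigr)\Bigr)^{d+2}
\]
with the polynomials of degree at most $N+1$ in the local coordinates $\sin2\pi(\xi_i-x_i)$.

By induction, for $n\ge2$,
\begin{align*}
f_n&=2D^nF[\nabla F,\dots,\nabla F]+(\text{derivatives of $F$ of order at most }n-1)\;,\\
\nabla f_n&=2D^{n+1}F[\nabla F,\dots,\nabla F,\,\cdot\,]+(\text{derivatives of $F$ of order at most }n)\;,
\end{align*}
where the brackets stand for polynomials in these derivatives. Because of this triangular structure, on the set where $\nabla F(x)\ne0$ and $x\ne y$, the maps
\[
P\mapsto\bigl(\nabla f_n(x)\bigr)_{n=2}^N\;,\qquad P\mapsto\bigl(f_n(x)-f_n(y)\bigr)_{n=2}^N
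\]
are submersions.

The $d\times(N-1)$ matrices of rank less than $d$ form a finite union of submanifolds of codimension at least $N-d>d$. Hence the pairs $(x,P)$ for which $\nabla F(x)\neq0$ and the $\nabla f_n(x)$ fail to span $\R^d$ project to a null set in $\mathcal P$. Likewise, since $N-1>2d$, the triples $(x,y,P)$ for which the second map vanishes project to a null set.

Take $P$ outside these two sets, and let $\nabla F(x)\ne0$. The functions $f_n$ distinguish $x$ from every other point of $\T^d$, and their gradients at $x$ span $\R^d$. The functions $X_0f_n=v\cdot\nabla f_n$ then determine $v$, and the differentials of the $f_n$ and $X_0f_n$ together span the cotangent space. This is \eqref{e:suff}. Finally, $F$ is non-constant for almost every $P$.
\end{proof}

On the circle, for analytic potentials, the condition can be identified exactly.

\begin{proposition}\label{prop:circle}
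Let $d=m=1$ and let $F$ be real analytic. If no isometry of the circle other than the identity preserves $F$, then the conclusions of Theorem~\ref{theo:main} hold for all $H$ and $b$. If such an isometry exists and $b=0$, then almost surely the global minimiser is not unique.
\end{proposition}

\begin{proof}
Assume that $F$ has no symmetry; in particular it is not constant. Let $F'(x)\ne0$. The differentials of $F$ and $X_0F=vF'$ span at $(x,v)$, which is (a).

To check (b), suppose that all elements of $\CO$ agree at $(x,v)$ and $(\tilde x,\tilde v)$. Then $F(\tilde x)=F(x)=:\ell$ and $F'(\tilde x)^2=F'(x)^2>0$. We can write $F'^2=U\circ F$ near $x$ and $F'^2=\tilde U\circ F$ near $\tilde x$, with $U$ and $\tilde U$ analytic and positive near $\ell$. Near $x$ we have
\[
f_{n+1}=\bigl((U\partial)^nU\bigr)\circ F\;,
\]
and similarly near $\tilde x$. The values of the $f_n$ thus determine the Taylor coefficients of $U$ and $\tilde U$ one after another, so $U=\tilde U$.

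Let $\epsilon$ be the sign of $F'(x)F'(\tilde x)$. The functions $s\mapsto F(x+s)$ and $s\mapsto F(\tilde x+\epsilon s)$ solve the same equation $u'=\pm\sqrt{U(u)}$ with the same initial value. They agree near $0$, and hence everywhere by analyticity. The absence of symmetries forces $\tilde x=x$, and then $vF'(x)=\tilde vF'(x)$ gives $\tilde v=v$. This proves \eqref{e:suff}.

Conversely, let $b=0$ and let $\iota$ be a non-trivial isometry preserving $F$. If $F$ is constant, then all constant curves are global minimisers. Otherwise, note that $\iota$ maps global minimisers to global minimisers. A unique global minimiser would stay in the finite set of fixed points of $\iota$, and so would be constant. This contradicts Lemma~\ref{lem:cross}, applied to two different levels.
\end{proof}

For example, the single potential $F(x)=\cos2\pi x+\sin4\pi x$ gives a unique hyperbolic global minimiser and exponential convergence. For $F(x)=\cos2\pi x$ and $b=0$ there are at least two global minimisers, although (a) holds wherever $F'\ne0$. Condition (b) can therefore not be dropped from Theorem~\ref{theo:main}.

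\end{document}
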